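\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\diam}{diam}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Spaces not quasi-isometric to Cayley graphs:\\ a proof by counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Eskin, Fisher and Whyte that,
for $m\neq n$, neither the Lie group $\Sol(m,n)$ nor the
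Diestel-Leader graph $\DL(m,n)$ is quasi-isometric to a finitely
generated group. We also recover their theorem that the
quasi-isometries of these spaces respect height, with uniform bounds.

One counting argument handles both families. It uses no coarse
differentiation and no conjugation theorem for boundary actions.
\end{abstract}

\section{Introduction and statements of results}
\label{sec:intro}

A finite generating set turns a group into a connected graph, its
Cayley graph, and so into a metric space on which the group acts
transitively by isometries. This space depends on the generators, but
only up to the following equivalence.

\begin{definition}
A map $\phi:X\to X'$ of metric spaces is a
{\em $(\kappa,C)$-quasi-isometry} if its image is $C$-dense and
\[
\kappa^{-1}d(x,y)-C\le d(\phi x,\phi y)\le \kappa\, d(x,y)+C
\qquad\text{for all } x,y\in X .
\]
\end{definition}

Woess asked whether every connected, locally finite, vertex-transitive
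graph is quasi-isometric to a Cayley graph, see \cite{SW,DL}. Diestel
and Leader proposed counterexamples \cite{DL}. Eskin, Fisher and Whyte
\cite{EFW1} proved that these are indeed counterexamples, and proved
the corresponding statement for a family of solvable Lie groups. Our
aim is a simpler proof of both results.

We begin with the Lie groups. For real $m,n>0$, let $\Sol(m,n)$ be the
semidirect product $\R^2\rtimes\R$ in which $z\in\R$ acts by
$(x,y)\mapsto(e^{mz}x,e^{-nz}y)$. It carries the left invariant metric
$dz^2+e^{-2mz}dx^2+e^{2nz}dy^2$, and its {\em height} function is
$h(x,y,z)=z$.

\begin{theorem}[{\cite[Theorem 1.2]{EFW1}}]
\label{thm:sol}
If $m,n>0$ and $m\ne n$, then $\Sol(m,n)$ is not quasi-isometric to
any finitely generated group.
\end{theorem}

For integers $m,n\ge2$, take regular trees $T_1$ and $T_2$ of valences
$m+1$ and $n+1$. Give their vertices integer heights, in such a way
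that a vertex of $T_1$ has $m$ neighbors one unit below it and one
neighbor one unit above, while a vertex of $T_2$ has one below and $n$
above. A vertex of $\DL(m,n)$ is a pair of vertices, one from each
tree, of the same height $h$. Two pairs are adjacent if they are
adjacent in both coordinates. (The value $1$ is excluded for $m$ and
$n$ because it would give a tree.)

\begin{theorem}[{\cite[Theorem 1.4]{EFW1}}]
\label{thm:dl}
If $m,n\ge2$ and $m\ne n$, then $\DL(m,n)$ is not quasi-isometric to
any finitely generated group.
\end{theorem}

The proof in \cite{EFW1} uses coarse differentiation to find a scale
at which a quasi-isometry is close to a product map on most of the
points of most boxes. It then shows that these product maps preserve
the vertical orientation and lines them up. An induction over scales
removes the exceptional sets, and quadrilaterals turn a sublinear
error into a bounded one. Finally, theorems of Farb-Mosher and
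Mosher-Sageev-Whyte conjugate the resulting boundary actions to
actions by similarities. Ferragut \cite{Fe} extended the geometric
part of this scheme to general horospherical products. Taking his
theorem as input, Deng and Ni \cite{DN} computed the modular function
of any locally compact group quasi-isometric to such a product with
unequal exponents. The recent preprint \cite{O} obtains height
rigidity through invariant measures and reduced cohomology, but for
unimodular groups, which here means $m=n$. All proofs of
Theorems~\ref{thm:sol} and~\ref{thm:dl} that we know of go through
coarse differentiation.

Our starting point is the argument by which \cite[\S\S5.2--5.3]{EFW1}
exclude a reversal of orientation. There, a path that avoids a small
set is built from descending geodesics in the target and is pulled
back to the domain. We observe that this argument can be run on an
arbitrary quasi-isometry, with no product structure known beforehand,
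and that it then gives summable bounds. Summability leads directly to
a statement valid at every point with bounded error. Apart from
textbook facts on hyperbolic spaces, the proofs of
Theorems~\ref{thm:sol} and~\ref{thm:dl} below are self-contained. The
method needs $m\neq n$, and does not reprove the results of
\cite{EFW2} on the case $m=n$.

\section{Quasi-isometries respect height}
\label{sec:height}

As in \cite{EFW1}, the two theorems come from a statement about
individual quasi-isometries.

\begin{theorem}[cf.\ {\cite[Theorems 2.1 and 2.3]{EFW1}}]
\label{thm:height}
Suppose $m>n$ and $m'>n'$. Let $\phi$ be a $(\kappa,C)$-quasi-isometry
$\Sol(m,n)\to\Sol(m',n')$ or $\DL(m,n)\to\DL(m',n')$. Put $a=n/n'$ in
the first case and $a=\log n/\log n'$ in the second. Then for all
$x,y$,
\[
\bigl|\,h(\phi x)-h(\phi y)-a\,(h(x)-h(y))\,\bigr|\le M,
\]
where $M$ depends only on $\kappa$, $C$ and the two spaces.
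\end{theorem}

In particular $\phi$ carries each level set of $h$ to within uniformly
bounded Hausdorff distance of a level set. Nothing is lost by omitting
the case $m'=n'$, since then no such $\phi$ exists; see the remark in
\S\ref{sec:trap}.

\head{Outline of the proof.} Consider the Diestel-Leader graphs, and
let $\Phi$ be $\phi$ followed by projection to the first tree of the
target. Fix a vertex $o$ of that tree.

Step~I shows that, as one descends a typical vertical geodesic, its
$\Phi$-image rarely moves towards $o$. The reason is that two
descending segments which start at the same point and both move
towards $o$ must have images through a common vertex of the tree. In
the target they can then be joined by a path that goes down and comes
back up. The pullback of this path usually stays well below the
starting point, which forces the two segments to share a long initial
piece.

Step~II deduces that only a small part of the bottom of a box is
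mapped near $o$. The bottom of a box looks the same from all points of
the top, so we learn that from {\em every} point most descending rays
escape from $o$ linearly. Rays from two points with the same
$T_1$-coordinate merge, and it follows that $\Phi$ takes nearly the
same value at the two points.

Step~III compares the densities of the fibers over $T_1$ to control
the height. The general plan of first showing that the fibers over a
tree are preserved goes back to Farb and Mosher \cite{FM1}; see
\cite{FM2} for their rigidity results on the induced map of heights.

\section{Geometry of the model spaces}
\label{sec:geom}

\subsection{A common discrete model}

Given $p>1$, we consider a metric measure space $(K,\mu)$ of one of
two kinds. It is partitioned, for each $z\in\Z$, into {\em cells of
level $z$}.
\begin{itemize}
\item $K=\R$, with cells $[ip^z,(i+1)p^z)$, $i\in\Z$.
\item $p$ is an integer and $K=\Q_p$, by which we mean the set of
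lower ends of the tree that branches $p$-fold downwards. A cell of
level $z$ consists of the ends below a vertex of height $z$, and has
measure $p^z$. The distance between two distinct ends is the measure
of the smallest cell containing both.
\end{itemize}
We write $|\xi-\xi'|$ for the distance, and say that two sets
{\em touch} if their closures meet. In both cases a cell of level $z$
has diameter and measure $p^z$, a set of diameter $r$ has measure at
most $r$, and two points at distance at most $p^z$ lie in cells of
level $z$ that touch.

Take two such spaces $K_1$ and $K_2$, with parameters $p>q>1$, and put
\[
\lambda=p/q>1 .
\]
The {\em model space} $X$ is the following graph. A vertex is a triple
$x=(z,I,J)$, where $I\subset K_1$ is a cell of level $z$ and
$J\subset K_2$ is a cell of level $-z$. Its height is $h(x)=z$ and its
{\em rectangle} is $R(x)=I\times J$. Distinct vertices are adjacent if
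their heights differ by at most $1$ and their rectangles touch. The
graph has bounded degree. The rectangles at a given height partition
$K_1\times K_2$, and for the product measure
\[
\mu(R(x))=\lambda^{h(x)} .
\]
Dilating $K_1$ by $p$ and $K_2$ by $1/q$ gives an automorphism of $X$
that raises heights by $1$. We use it freely to normalize heights.

For $K_1=\Q_m$ and $K_2=\Q_n$, the graph $X$ is $\DL(m,n)$. For
$K_1=K_2=\R$, $p=e^m$ and $q=e^n$, the sets $I\times J\times[z,z+1)$
tile $\Sol(m,n)$ by left translates of $[0,1)^3$, and $X$ records
which tiles touch. All tiles have the same diameter and the same
volume, so a unit ball meets boundedly many of them. Hence the map
sending a point to its tile is a quasi-isometry $\Sol(m,n)\to X$, and
it changes heights by less than $1$. It therefore suffices to prove
our theorems for the graphs $X$.

\subsection{Vertical geodesics and horocycles}

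Each $(\xi,\eta)\in K_1\times K_2$ defines a {\em vertical geodesic}
$\gamma_{\xi,\eta}:\Z\to X$, whose value at $z$ is the vertex of
height $z$ whose rectangle contains $(\xi,\eta)$. We identify
$\gamma_{\xi,\eta}$ with $(\xi,\eta)$, so that $R(x)$ is the set of
vertical geodesics through $x$.

Let $Y$ be the graph whose vertices are the pairs $(z,I)$, with height
and adjacency defined as for $X$. Let $\pi:X\to Y$ forget $J$. We call
the fiber $H_v=\pi^{-1}(v)$ a {\em horocycle}. For $\eta\in K_2$, let
$v^\eta$ be the vertex of $H_v$ whose second cell contains $\eta$.
Both $\pi$ and $v\mapsto v^\eta$ are $1$-Lipschitz, and every vertex
of $X$ has the form $v^\eta$. Thus
\begin{equation}
\label{eq:lift}
d(x,H_v)=d(\pi x,v).
\end{equation}

Consecutive rectangles along a path $x_1,\dots,x_N$ in $X$ touch. So
for $(\xi,\eta)\in R(x_1)$ and $(\xi',\eta')\in R(x_N)$ we have
\begin{equation}
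\label{eq:move}
|\xi-\xi'|\le\sum_{i=1}^N p^{h(x_i)},\qquad
|\eta-\eta'|\le\sum_{i=1}^N q^{-h(x_i)} .
\end{equation}

\head{Notation.} In this section the constants implicit in $O(\cdot)$
depend only on $X$. The cardinality of a finite set $S$ is $|S|$.

\begin{lemma}[Slabs]
\label{lem:slab}
If a path with $N\ge2$ vertices has all its heights in $[z_0,z_1]$,
then its endpoints are at distance at most $3(z_1-z_0)+O(\log N)$.
\end{lemma}

\begin{proof}
In the notation of \eqref{eq:move}, $|\xi-\xi'|\le Np^{z_1}$ and
$|\eta-\eta'|\le Nq^{-z_0}$. From $x_1$, follow $\gamma_{\xi,\eta}$ up
to height $\lceil z_1+\log_pN\rceil$, where it is within one edge of
$\gamma_{\xi',\eta}$. Follow that geodesic down to height
$\lfloor z_0-\log_qN\rfloor$, where it is within one edge of
$\gamma_{\xi',\eta'}$. Then go up to $x_N$.
\end{proof}

\subsection{Detours}
\label{sec:trap}

The next lemma is a form of the trapping lemma of \cite[\S5.2]{EFW1}.

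\begin{lemma}[Detours]
\label{lem:detour}
For every finite set $S\subset X$ there is a set $\widehat S\subset X$
with $|\widehat S|=O(|S|)$ and the following property. Any two
vertices $x_1,x_2\notin\widehat S$ on the same horocycle are joined by
a path of length $O(d(x_1,x_2))$ that avoids $S$.
\end{lemma}

\begin{proof}
Let $\theta(x)$ be the probability that a uniformly chosen geodesic in
$R(x)$ meets $S$ at a height at most $h(x)$. For any vertex $y$ and
any $i\ge0$,
\begin{equation}
\label{eq:transport}
\sum_{x\,:\,h(x)=h(y)+i}\frac{\mu(R(x)\cap R(y))}{\mu(R(x))}
=\lambda^{-i}.
\end{equation}
Summing over $y\in S$ and $i\geq 0$ gives
$\sum_x\theta(x)\le|S|/(1-\lambda^{-1})$. So the set
$\widehat S=\{x:\theta(x)\ge1/2\}$ has $O(|S|)$ elements. It contains
$S$.

Let $x_1=(z,I,J_1)$ and $x_2=(z,I,J_2)$ lie outside $\widehat S$, at
distance $D\ge1$. Choose $\xi\in I$, $\eta_1\in J_1$ and
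$\eta_2\in J_2$ uniformly and independently. With positive probability
both $\gamma_{\xi,\eta_1}$ and $\gamma_{\xi,\eta_2}$ avoid $S$ at all
heights up to $z$. By \eqref{eq:move},
$|\eta_1-\eta_2|\le(D+1)q^{D-z}$, so at height
$z-D-\lceil\log_q(D+1)\rceil$ these geodesics are within one edge of
each other. Go down the first and come back up the second.
\end{proof}

\head{Remark.} By \eqref{eq:transport} with $i=1$, at most
$|S|/\lambda$ vertices of a finite set $S$ have all their neighbors in
$S$. So $X$ is a nonamenable graph. On the other hand $\Sol(n,n)$ and
$\DL(n,n)$ are quasi-isometric to finitely generated solvable groups.
Since amenability is a quasi-isometry invariant of graphs of bounded
degree, these spaces are not quasi-isometric to $X$.

\subsection{Chains in a hyperbolic graph}

The graph $Y$ is either a tree or, by the tiling argument above,
quasi-isometric to a hyperbolic plane. Hence its geodesic triangles
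are $\delta$-thin for some $\delta\ge1$
\cite[III.H.1.9 and III.H.1.17]{BH}. This means that the points of two
geodesics $[y,y']$ and $[y,y'']$ at distance $r$ from $y$ are within
$\delta$ of each other whenever
\begin{equation}
\label{eq:thin}
2r\le d(y,y')+d(y,y'')-d(y',y'').
\end{equation}
In particular, each side of a geodesic quadrilateral lies within
$2\delta$ of the union of the other three. The following estimate is
the familiar one used to construct visual metrics, cf.\
\cite[III.H.3]{BH}.

\begin{lemma}[Chains]
\label{lem:chain}
Let $o,y_0,\dots,y_N\in Y$, with $d(y_i,y_{i+1})\le L$ for all $i$. Put
$\omega(y)=2^{-d(o,y)/(2\delta)}$ and $A=2^{1+L/\delta}$. Then every
point $y$ of a geodesic $[y_0,y_N]$ satisfies
\[
\omega(y)\le A\sum_{i=0}^N\omega(y_i).
\]
\end{lemma}

\begin{proof}
We induct on $N$, the case $N=0$ being clear. Call the sum $\Sigma$.
Choose $i$ so that the terms before the $i$th add up to at most
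$\Sigma/2$, and so do the terms after it. Consider geodesics
$[y_0,y_{i-1}]$, $[y_{i-1},y_{i+1}]$ and $[y_{i+1},y_N]$. (If $i=0$,
omit the first and start the second at $y_0$; similarly if $i=N$.) On
the first and third, $\omega\le A\Sigma/2$ by induction. The same
bound holds on the second, which lies within $2L$ of $y_i$. Now $y$ is
within $2\delta$ of one of the three, and over this distance $\omega$
changes by a factor of at most $2$.
\end{proof}

\section{Step I}
\label{sec:one}

\head{Setup and notation.} In Sections
\ref{sec:one}--\ref{sec:three}, $X$ and $X'$ are model spaces, with
parameters $p>q$ and $p'>q'$. We write $\pi$ and $h$ for the
projection and the height in either space.
\begin{itemize}
\item $\phi:X\to X'$ is a $(\kappa,C)$-quasi-isometry of the vertex
sets and $\psi$ is a coarse inverse. There is $L\ge1$, depending only
on $\kappa$ and $C$, such that $\phi$ and $\psi$ are $L$-Lipschitz and
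$\psi\phi$ and $\phi\psi$ move no vertex by more than $L$.
\item $\Phi=\pi\circ\phi:X\to Y'$, and $\epsilon=1/(30L)$. The
constants $\delta$ and $A$ are those of Lemma~\ref{lem:chain} for $Y'$.
\item Implicit constants, and the meaning of ``large $k$'', depend
only on $L$, $X$ and $X'$. For example, $\phi$ and $\psi$ are
$O(1)$-to-one, since degrees are bounded.
\end{itemize}

Fix a vertex $o\in Y'$, a cell $I\subset K_1$ of level $k$ and a cell
$J\subset K_2$ of level $0$. Between heights $0$ and $k$, the vertical
geodesics in $I\times J$ sweep out a box, much as in \cite{EFW1}.
Choose $\gamma$ uniformly in $I\times J$, a set of measure $p^k$, and
put
\[
\Delta(t)=d(\Phi\gamma(t),o),\qquad s=\lfloor\sqrt k\rfloor .
\]
The goal of this section is the following estimate.

\begin{proposition}
\label{prop:local}
For large $k$ and every integer $t\in[k^{3/4},k/2]$,
\[
\Prob\bigl(\Delta(t)-\Delta(t-s)\ge\epsilon s\bigr)\le k^{-3}.
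\]
\end{proposition}

\head{Remark.} The particular powers of $k$ are unimportant. What we
use is that $\log k\ll s\ll t$ and $s\ll k-t$.

\begin{proof}
Let $E$ be the event in question. Put $r=\lfloor\epsilon s\rfloor$ and
$j=\lfloor r/(3L)\rfloor$. Both are comparable to $\sqrt k$.

Let $I^*$ be the closed $p^k$-neighborhood of $I$ and $J^*$ the closed
$1$-neighborhood of $J$. Let $\Lambda_z$ be the set of vertices of
height $z$ whose rectangles lie in $I^*\times J^*$. Comparing
measures,
\begin{equation}
\label{eq:level}
|\Lambda_z|\le9p^k\lambda^{-z}.
\end{equation}
For large $k$ we have $O(s)\,p^{t+O(s)}\le p^k$ and
$O(s)\,q^{-t+O(s)}\le1$. So by \eqref{eq:move},
\begin{equation}
\label{eq:inside}
\text{every vertex $x$ within $O(s)$ of $\gamma(t)$ belongs to
$\Lambda_{h(x)}$.}
\end{equation}
We will use $\Lambda_{t-j}$ as a barrier. Apply Lemma~\ref{lem:detour}
in $X'$ to
\[
S=\{x'\in X' : d(\psi x',\Lambda_{t-j})\le L\}.
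\]
It gives a set $\widehat S\subset X'$ with
$|\widehat S|=O(p^k\lambda^{j-t})$.

\head{A horocycle determined by $\gamma(t)$.} For each $y\in X$ with
$d(\Phi y,o)\ge r$, fix a geodesic from $\Phi y$ to $o$, and let
$w(y)\in Y'$ be its vertex at distance $r$ from $\Phi y$.

Suppose $\gamma\in E$ and write $y=\gamma(t)$. Then
\[
d(\Phi y,\Phi\gamma(t-s))\ge\Delta(t)-\Delta(t-s)\ge r .
\]
By \eqref{eq:thin}, $w(y)$ is within $\delta$ of a geodesic from
$\Phi y$ to $\Phi\gamma(t-s)$. Apply Lemma~\ref{lem:chain} to the
chain $\Phi\gamma(t-s),\dots,\Phi\gamma(t)$, with $w(y)$ as base
point. We get $\tau\in[t-s,t]$ with
$d(\Phi\gamma(\tau),w(y))=O(\log k)$. Since $\Phi$ is $L$-Lipschitz,
$L(t-\tau)\ge r-O(\log k)\ge2r/3$. Using \eqref{eq:lift}, we have
therefore found a time $\tau$ and a vertex $x'\in X'$ with
\begin{equation}
\label{eq:witness}
t-s\le\tau\le t-2j,\qquad x'\in H_{w(\gamma(t))},\qquad
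d(x',\phi\gamma(\tau))=O(\log k).
\end{equation}
It follows that $d(\psi x',\gamma(\tau))=O(\log k)$ as well. We make
one such choice for each of the finitely many possible segments
$\gamma|_{[t-s,t]}$, and we split $E$ into the part $E_1$ on which
$x'\in\widehat S$ and the part $E_2$ on which $x'\notin\widehat S$.

\head{The event $E_1$.} Here $\gamma$ meets the
$O(\log k)$-neighborhood of $\psi(\widehat S)$ at a height at most
$t-2j$. This neighborhood has at most $k^{O(1)}p^k\lambda^{j-t}$
vertices. A given vertex of height at most $t-2j$ lies on $\gamma$
with probability at most $p^{-k}\lambda^{t-2j}$. Hence
\[
\Prob(E_1)\le k^{O(1)}\lambda^{-j}.
\]

\head{The event $E_2$.} Suppose that $\gamma_1=(\xi_1,\eta_1)$ and
$\gamma_2=(\xi_2,\eta_2)$ belong to $E_2$ and pass through the same
vertex $y$ at height $t$. Let $\tau_i$ and $x_i'$ be as in
\eqref{eq:witness}. Then $x_1'$ and $x_2'$ lie on the same horocycle
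$H_{w(y)}$, outside $\widehat S$, at distance $O(s)$. So they are
joined by a path of length $O(s)$ that avoids $S$.

Apply $\psi$ to this path and join consecutive image points by
geodesics. By the definition of $S$, the result avoids
$\Lambda_{t-j}$. Extend it at both ends, by geodesics of length
$O(\log k)<j$, to $\gamma_1(\tau_1)$ and $\gamma_2(\tau_2)$. The
extensions stay below height $t-j$, because $\tau_i\le t-2j$. We now
have a path of length $O(s)$ from $\gamma_1(\tau_1)$ to
$\gamma_2(\tau_2)$ which avoids $\Lambda_{t-j}$ and stays within
$O(s)$ of $y$. By \eqref{eq:inside} it has no vertex of height $t-j$
at all, so it lies entirely below that height. Then \eqref{eq:move}
gives
\[
|\xi_1-\xi_2|=O(s\,p^{t-j}).
\]
Consequently
$\mu(E_2\cap R(y))=O(s\,p^{t-j}q^{-t})=O(s\,p^{-j}\lambda^t)$. We sum
over $y\in\Lambda_t$, using \eqref{eq:level}, and divide by $p^k$, to
get
\[
\Prob(E_2)=O(s\,p^{-j}).
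\]
Since $j$ is comparable to $\sqrt k$, the two bounds add up to less
than $k^{-3}$ for large $k$.
\end{proof}

\section{Step II}
\label{sec:two}

In this section we show that $\phi$ sends horocycles close to
horocycles.

\begin{theorem}
\label{thm:horo}
For every $v\in Y$, the set $\Phi(H_v)\subset Y'$ has diameter $O(1)$.
\end{theorem}

We first derive from Step~I an estimate in which $\eta$ is no longer
random.

\begin{lemma}[Escape]
\label{lem:escape}
There is $k_0=O(1)$ with the following property. Let $(z,I)\in Y$,
$\eta\in K_2$, $o\in Y'$ and $k\ge k_0$. If $\xi$ is chosen uniformly
in $I$, then
\[
\Prob\bigl(d(\Phi\gamma_{\xi,\eta}(z-k),o)\le\epsilon k\bigr)\le k^{-2}.
\]
\end{lemma}

\begin{proof}
Normalize heights so that $z=k$, and let $J$ be the cell of level $0$
containing $\eta$. The vertex $\gamma_{\xi,\eta}(0)$ does not change
when $\eta$ varies in $J$. So, in the notation of \S\ref{sec:one}, the
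probability to be estimated is $\Prob(\Delta(0)\le\epsilon k)$.

By Proposition~\ref{prop:local}, with probability at least $1-k^{-2}$,
\begin{equation}
\label{eq:good}
\Delta(t)<\Delta(t-s)+\epsilon s
\qquad\text{for all integers } t\in[k^{3/4},k/2].
\end{equation}
We claim that \eqref{eq:good} implies $\Delta(0)>\epsilon k$ when $k$
is large. Suppose not, and put $T=\lfloor k/2\rfloor$. Starting from
any $t\in[0,T]$, apply \eqref{eq:good} repeatedly until the time falls
below $k^{3/4}$. This gives
\[
\Delta(t)\le\Delta(0)+Lk^{3/4}+\epsilon k/2\le2\epsilon k .
\]
So the vertices $\phi\gamma(0),\dots,\phi\gamma(T)$ have heights
within $2\epsilon k$ of $h(o)$. Joining them by geodesics and applying
Lemma~\ref{lem:slab} in $X'$, we obtain
\[
T/L-2\le d(\phi\gamma(0),\phi\gamma(T))\le12\epsilon k+O(\log k).
\]
As $12\epsilon=2/(5L)$, this is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horo}]
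Let $v=(z,I)$, and let $x_i=v^{\eta_i}$ for $i=1,2$. Put
$D=\lfloor d(\Phi x_1,\Phi x_2)/2\rfloor$. On a geodesic from
$\Phi x_1$ to $\Phi x_2$, choose a vertex $o$ at distance at least $D$
from both ends.

We may assume $k_0\ge4$, so that $2\sum_{k\ge k_0}k^{-2}<1$. By
Lemma~\ref{lem:escape} there is then a single $\xi\in I$ for which the
two sequences $\sigma_i(k)=\Phi\gamma_{\xi,\eta_i}(z-k)$ satisfy
$d(\sigma_i(k),o)>\epsilon k$ for all $k\ge k_0$. Since
$\sigma_i(0)=\Phi x_i$, we have
\[
d(\sigma_i(k),o)\ge\max\{D-Lk,\ \epsilon(k-k_0)\}
\qquad\text{for all } k\ge0 .
\]
Far enough down, $\gamma_{\xi,\eta_1}$ and $\gamma_{\xi,\eta_2}$ are
within one edge of each other. So for some $N$ the chain
\[
\sigma_1(0),\dots,\sigma_1(N),\sigma_2(N),\dots,\sigma_2(0)
\]
has all its steps of size at most $L$. Lemma~\ref{lem:chain}, with
$y=o$, gives
\[
1\le2A\sum_{k=0}^\infty
2^{-\max\{D-Lk,\ \epsilon(k-k_0)\}/(2\delta)} .
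\]
The right side depends only on $D$, $L$, $\delta$ and $k_0$. By
dominated convergence it tends to $0$ as $D\to\infty$. Hence $D=O(1)$.
\end{proof}

\section{Step III}
\label{sec:three}

We now prove Theorem~\ref{thm:height}, in the following form: with
$a=\log q/\log q'$,
\begin{equation}
\label{eq:height}
h(\phi x)-h(\phi y)=a\,(h(x)-h(y))+O(1)\qquad\text{for all } x,y\in X .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
For each $v\in Y$ choose $v'\in\Phi(H_v)$. By Theorem~\ref{thm:horo}
and \eqref{eq:lift}, $\phi(H_v)$ lies within $O(1)$ of $H_{v'}$. In
particular $\psi$ sends some vertex of $H_{v'}$ to within $O(1)$ of
$H_v$. By Theorem~\ref{thm:horo} applied to $\psi$, and
\eqref{eq:lift} again, it does so for every vertex of $H_{v'}$. Moving
the values of $\phi$ and $\psi$ by $O(1)$, we get $O(1)$-to-one maps
\[
\phi_v:H_v\to H_{v'},\qquad\psi_v:H_{v'}\to H_v .
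\]

Fix $u,v\in Y$, and let $W\subset K_2$ be a cell of very high level.
We transport $W$ to $X'$ along $H_u$ and back along $H_v$. That is, we
define in turn
\begin{align*}
B&=\{u^\eta:\eta\in W\}, &
W'&=\text{the union of the second cells of }\phi_u(B),\\
B'&=\{(v')^{\eta}:\eta\in W'\}, &
W''&=\text{the union of the second cells of }\psi_v(B').
\end{align*}
The second cells of the vertices of $H_u$ partition $K_2$ into sets of
measure $q^{-h(u)}$, and similarly for the other three horocycles. So,
for some $c>0$ depending only on $L$, $X$ and $X'$,
\begin{align*}
|B|&\ge q^{h(u)}\mu(W), & \mu(W')&\ge c\,(q')^{-h(u')}|B|,\\
|B'|&\ge (q')^{h(v')}\mu(W'), & \mu(W'')&\ge c\,q^{-h(v)}|B'| .
\end{align*}

Each vertex of $B'$ is within $d(u',v')$ of $\phi_u(B)$. So each
vertex of $\psi_v(B')$ is within $L\,d(u',v')+O(1)$ of $B$. By
\eqref{eq:move}, $W''$ lies in the $\rho$-neighborhood of $W$, where
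$\rho$ depends on $u$ and $v$ but not on $W$. Thus
$\mu(W'')\le\diam W+2\rho=\mu(W)+2\rho$. Multiplying the four
inequalities and letting $\mu(W)\to\infty$, we find
\[
(q')^{h(v')-h(u')}\le c^{-2}\,q^{h(v)-h(u)} .
\]
The same holds with $u$ and $v$ exchanged. Taking logarithms gives
$h(v')-h(u')=a\,(h(v)-h(u))+O(1)$. Since $h(\phi x)=h(v')+O(1)$ for
all $x\in H_v$, this is \eqref{eq:height}.
\end{proof}

\section{Deduction of the main theorems}
\label{sec:groups}

In a Cayley graph, an orientation of the edges that is invariant under
the group has equal in-degree and out-degree, because inversion
exchanges the two. This is the classical obstruction to $\DL(m,n)$
being a Cayley graph, cf.\ \cite{DL}. We apply the same idea to long
paths. Deng and Ni \cite[Appendix]{DN} also derive the obstruction
from a counting identity for unimodular groups, working with boundary
actions. Counting the endpoints of paths with prescribed heights is a
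tool in \cite{O} as well.

\begin{lemma}
\label{lem:count}
Fix $y_0\in X$, a real number $b\ne0$ and a constant $C_1$. Consider
all sequences $y_0,\dots,y_k$ in $X$ with
\[
d(y_i,y_{i+1})\le C_1\quad\text{and}\quad|h(y_i)-h(y_0)-bi|\le C_1 .
\]
The number of possible endpoints $y_k$ is $O(q^{bk})$ if $b>0$, and
$O(p^{-bk})$ if $b<0$, with constants independent of $k$.
\end{lemma}

\begin{proof}
Normalize so that $h(y_0)=0$, and join consecutive points by
geodesics. The sums in \eqref{eq:move} are then bounded by geometric
series. If $b>0$, all the rectangles $R(y_k)$ therefore lie in one
product of sets of diameters $O(p^{bk})$ and $O(1)$. If $b<0$, the
diameters are $O(1)$ and $O(q^{-bk})$. There are $O(1)$ possible
heights for $y_k$. At each of them the rectangles are disjoint and
have measure comparable to $\lambda^{bk}$. Dividing the measure of the
product by $\lambda^{bk}$ gives the result.
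\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sol} and~\ref{thm:dl}]
After exchanging the two factors and reversing the height if
necessary, we may assume $m>n$. Suppose a finitely generated group
$\Gamma$ admits a quasi-isometry $f:\Gamma\to X$ to the corresponding
model space, with coarse inverse $\bar f$. Implicit constants may now
depend on $\Gamma$, $f$ and $\bar f$. Normalize so that $x=f(e)$ has
height $0$, and put $\beta=h\circ f$.

The maps $y\mapsto f(g\bar f(y))$, for $g\in\Gamma$, are
quasi-isometries of $X$ with uniform constants. They satisfy
\eqref{eq:height} with $a=1$. Evaluating at $f(g')$ and $f(e)$ gives
\begin{equation}
\label{eq:qm}
\beta(gg')=\beta(g)+\beta(g')+O(1)\qquad\text{for all } g,g'\in\Gamma .
\end{equation}

The vertical geodesics through $x$ pass through at least $p^k$
distinct vertices of height $-k$. Since $\bar f$ is $O(1)$-to-one, the
set
\[
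G_k=\{\bar f(\gamma(-k)):\gamma\in R(x)\}\subset\Gamma
\]
satisfies $p^k=O(|G_k|)$.

Now we count the inverses of its elements. Given $\gamma\in R(x)$, put
$g_0=e$ and $g_i=\bar f(\gamma(-i))$ for $1\le i\le k$. This sequence
has steps of size $O(1)$, and $\beta(g_i)=-i+O(1)$. Translate it by
$g_k^{-1}$ and read it backwards, setting
\[
y_i=f(g_k^{-1}g_{k-i}),\qquad 0\le i\le k .
\]
The new sequence runs from $x$ to $f(g_k^{-1})$ with steps of size
$O(1)$. By \eqref{eq:qm},
\[
h(y_i)=\beta(g_{k-i})-\beta(g_k)+O(1)=i+O(1).
\]
By Lemma~\ref{lem:count} there are only $O(q^k)$ possibilities for
$f(g_k^{-1})$. As $f$ is $O(1)$-to-one, $|G_k|=|G_k^{-1}|=O(q^k)$.
Thus $p^k=O(q^k)$ for all $k$, which contradicts $p>q$.
\end{proof}

The same lemma recovers the numerical invariant found in \cite{EFW1}.

\begin{corollary}
If the model spaces $X$ and $X'$ are quasi-isometric, then
$\log p/\log p'=\log q/\log q'$. In particular, for $m>n$ and $m'>n'$,
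the groups $\Sol(m,n)$ and $\Sol(m',n')$ are quasi-isometric exactly
when $m/m'=n/n'$.
\end{corollary}

\begin{proof}
Let $a=\log q/\log q'$. By \eqref{eq:height}, a quasi-isometry sends
the descending vertical segments of length $k$ from a fixed vertex to
sequences as in Lemma~\ref{lem:count}, with $b=-a$. Hence
$p^k=O((p')^{ak})$, and so $p\le(p')^a$. A coarse inverse gives
$p'\le p^{1/a}$. Conversely, if $m/m'=n/n'=a$, then
$(x,y,z)\mapsto(x,y,az)$ is a bilipschitz map from $\Sol(m,n)$ onto
$\Sol(m',n')$.
\end{proof}

\end{document}
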